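\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{xspace}
\usepackage[noend]{algorithmic}
\usepackage{algorithm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\LOCAL}{$\mathsf{LOCAL}$\xspace}
\newcommand{\CONGEST}{$\mathsf{CONGEST}$\xspace}
\newcommand{\BCONGEST}{$\mathsf{BCONGEST}$\xspace}
\newcommand{\trycolor}{\textsc{TryColor}\xspace}
\newcommand{\rct}{\textsc{RandomColorTrial}\xspace}
\newcommand{\probe}{\textsc{ProbingTrial}\xspace}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ID}{\mathrm{ID}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\poly}{poly}

\title{Distributed List Coloring by Linear Probing}
\author{Claude}
\date{Autonomous unpublished manuscript}

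\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that solves $(\deg+1)$-list coloring in
$O(\log^3\log n)$ rounds of the broadcast \CONGEST model, in which a node sends
one $O(\log n)$-bit message per round, the same to all of its neighbors. Such a
bound was known in this model only when all nodes share the palette
$\{1,\dots,\Delta+1\}$. For lists, even of size $\Delta+1$, the best bound in
terms of $n$ was $O(\log n)$, so the improvement is exponential.

The algorithm computes no sparse--dense decomposition and elects no leaders. To
our knowledge, it is the first sublogarithmic $(\Delta+1)$-coloring algorithm
for general graphs, even in the \LOCAL model, that does without them. Its main
step is a new color trial: a node announces a random color and then resolves the
collisions that it hears by linear probing in its own palette. In
$O(\log\log n)$ rounds the algorithm reduces any instance to one of maximum
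degree $O(\log^2 n)$, and it colors the whole graph if the lists have
$\Theta(\log^2 n)$ spare colors.
\end{abstract}

\tableofcontents

\section{Introduction}

In the \emph{$(\deg+1)$-list coloring problem}, every node $v$ of an $n$-node
network $G$ holds a list of at least $\deg(v)+1$ colors. It must choose one of
them so that adjacent nodes choose differently. This is the problem that the
sequential greedy algorithm solves. If $\Delta$ is the maximum degree, it
contains $(\Delta+1)$-list coloring and ordinary $(\Delta+1)$-coloring.

The nodes communicate in synchronous rounds. In \LOCAL, messages are unbounded.
In \CONGEST, a node may send a different $O(\log n)$-bit message along each
edge. In \emph{broadcast} \CONGEST, or \BCONGEST, it sends a single
$O(\log n)$-bit message, which all of its neighbors receive.

\paragraph{Distributed Coloring, State of the Art.}
If the nodes repeatedly try random available colors, they finish in $O(\log n)$
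rounds~\cite{Joh99}. This algorithm needs only broadcasts, accepts arbitrary
lists, and treats all nodes alike. Algorithms running in $\poly(\log\log n)$
rounds are now known, but they are of a very different kind. They split the graph
into sparse nodes and almost-cliques, and then coordinate the nodes of each
almost-clique. Halld\'orsson, Kuhn, Maus and Tonoyan~\cite{HKMT21} were the first
to carry out this plan in \CONGEST. They noted that it was the only known route
to sublogarithmic time, and it has remained so. All known implementations for
lists rely on sending different messages to different neighbors. This leaves the
following question.

\begin{center}
\begin{minipage}{0.9\textwidth}\itshape
Can list coloring be solved in $\poly(\log\log n)$ rounds with broadcasts alone,
and can it be done without decomposing the graph?
\end{minipage}
\end{center}

\paragraph{Our Main Contribution.} The answer to both parts is yes.

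\begin{theorem}[simplified]\label{thm:main}
The $(\deg+1)$-list coloring problem can be solved in $O(\log^3\log n)$ rounds of
\BCONGEST, with high probability.
\end{theorem}

Randomized $(\Delta+1)$-coloring needs $\Omega(\sqrt{\log\log n/\log\log\log n})$
rounds even in \LOCAL~\cite{BBD26}. The complexity of list coloring with
broadcasts is therefore $(\log\log n)^{\Theta(1)}$. The cubic term comes only
from graphs of polylogarithmic degree. Our main technical result deals with
everything else.

\begin{theorem}\label{thm:reduction}
There is a threshold $\theta=O(\log^2 n)$ and an $O(\log\log n)$-round \BCONGEST
algorithm that, given a $(\deg+1)$-list coloring instance, computes a partial
proper coloring with the following property. With high probability, every
uncolored node has fewer than $\theta$ available colors and fewer than $\theta$
uncolored neighbors. In particular, if every list has size at least
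$\deg(v)+\theta$, the algorithm colors the whole graph.
\end{theorem}

The core of this algorithm alternates two color trials, with one schedule of
parameters for all nodes. Apart from identifiers, its messages contain only a
color and a palette size. No node learns whether it is sparse or dense, or
whether two of its neighbors are adjacent.

\paragraph{History of Randomized Coloring in the \LOCAL Model.}
Barenboim, Elkin, Pettie and Schneider~\cite{BEPS16} used graph shattering to
reach $O(\log\Delta)$ rounds, plus the deterministic complexity on
$\poly(\log n)$ nodes. Schneider and Wattenhofer~\cite{SW10} showed that spare
colors make coloring very fast. Elkin, Pettie and Su~\cite{EPS15} obtained such
slack from local sparsity. Harris, Schneider and Su~\cite{HSS18} gave the first
$o(\log n)$-round algorithm, using a decomposition inspired by
Reed~\cite{Reed98}. Chang, Li and Pettie~\cite{CLP20} reduced the preshattering
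time to $O(\log^* n)$, and Halld\'orsson, Kuhn, Nolin and Tonoyan~\cite{HKNT22}
extended this to $(\deg+1)$-lists. With the deterministic algorithm of Ghaffari
and Grunau~\cite{GG24}, the best bound is now $\tilde O(\log^{5/3}\log n)$.

\paragraph{State of the Art in the \CONGEST and \BCONGEST Models.}
For $(\Delta+1)$-list coloring in \CONGEST, the $O(\log^5\log n)$ bound
of~\cite{HKMT21} was improved to $O(\log^3\log n)$ by Halld\'orsson, Nolin and
Tonoyan~\cite{HNT21}, using the rounding method of Ghaffari and
Kuhn~\cite{GK21}. The same authors solved the $(\deg+1)$-list problem in
$O(\log^5\log n)$ rounds~\cite{HNT22}. The closest work to ours is by Flin,
Ghaffari, Halld\'orsson, Kuhn and Nolin~\cite{FGHKN23}. They compute a
$(\Delta+1)$-coloring in $O(\log^3\log n)$ rounds of \BCONGEST. Their algorithm
builds an almost-clique decomposition, and it depends on all nodes drawing from
the same $\Delta+1$ colors. We know of no earlier $o(\log n)$-round \BCONGEST
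algorithm for lists.

Our result has limits. It does not improve the best bound in \LOCAL, and it does
not close the gap to the lower bound of~\cite{BBD26}. When all degrees are large,
the algorithms of~\cite{HNT21,HNT22,FGHKN23} take $O(\log^* n)$ rounds in their
respective settings, and we do not match this. We have not optimized constants,
and they are large.

\section{Technical Overview}

The \emph{palette} $\Psi(v)$ of an uncolored node $v$ consists of the colors in
its list that no neighbor has taken. Its \emph{slack} is its palette size minus
its number of uncolored neighbors. We write $u\prec v$ if $(|\Psi(u)|,\ID(u))$ is
lexicographically smaller than $(|\Psi(v)|,\ID(v))$. Both of our trials end with
the following step.

\begin{algorithm}[H]
\caption{\trycolor (node $v$, with at most one candidate $y_v\in\Psi(v)$)}
\begin{algorithmic}[1]
\STATE Broadcast $|\Psi(v)|$ and the candidate.
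\STATE Take $y_v$ permanently, unless a neighbor $u\prec v$ has the same candidate.
\STATE Announce the outcome and update the palette.
\end{algorithmic}
\end{algorithm}

In $\rct(\pi)$, each node wakes up independently with probability $\pi$, picks a
uniform color from its palette as its candidate, and runs \trycolor.

\paragraph{Coloring Cliques by Linear Probing.}
In a clique whose nodes share a tight palette, \rct colors only a constant
fraction of the nodes. Earlier algorithms overcome this by having the clique
distribute distinct candidates, through a leader~\cite{HSS18,HKMT21,HNT21} or a
jointly computed permutation~\cite{FGHKN23}.

We instead view the palette as a hash table and the random picks as hash values.
In a true clique, every node hears all picks and can insert them into the table
by linear probing~\cite{KW66}. All nodes compute the same table, so they get
distinct colors. In a graph that is only close to a clique, the nodes hear
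different picks and have different tables. But if a $\gamma$ fraction of the
nodes stay silent, the slot of a node typically depends only on the
$\poly(1/\gamma)$ table entries next to its pick. A disagreement between two
views therefore does only local damage.

\begin{algorithm}[H]
\caption{$\probe(\gamma)$ (node $v$; let $k=\lceil\gamma^{-3}\rceil$)}
\label{alg:probe}
\begin{algorithmic}[1]
\STATE With probability $1-\gamma$, pick $x_v\in\Psi(v)$ uniformly and broadcast it.
Otherwise, skip to line~\ref{st:try} without a candidate. Nodes with picks are
ordered by $(x_u,\ID(u))$.
\STATE Let $W_v$ consist of the $k$ largest colors of $\Psi(v)$ that are at most $x_v$
(all of them, if there are fewer).
\STATE Let $Q_v$ consist of $v$ and its earlier neighbors $u$ with $x_u\in W_v$.
\STATE If $|Q_v|\le k$, go through $Q_v$ in order, and assign to each $u$ the smallest
unassigned color of $\Psi(v)$ that is at least $x_u$. If $v$ is assigned a color, this
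is its candidate $y_v$.
\STATE Run \trycolor.\label{st:try}
\end{algorithmic}
\end{algorithm}

Lines 2--4 are local computation. Lemma~\ref{lem:probe} shows that this trial
colors all but an $O(\gamma)$ fraction of any large set of nodes whose palettes
and neighborhoods agree up to a $\poly(\gamma)$ fraction. The set need not be
identified, and the rest of the graph can be arbitrary.

\paragraph{Slack Generation or Degree Reduction.}
A node gains slack when a neighbor takes a color outside its palette, or when two
neighbors take the same color~\cite{EPS15,HKMT21,HKNT22}. We show that if a node
is unlikely to gain much slack, then most of its neighborhood is covered by sets
of the kind just described. There may be many such sets, of very different sizes.
This gives a dichotomy that holds for every node, whatever the degrees around it.

\medskip\noindent\textbf{Lemma~\ref{lem:dichotomy}} (informal)\textbf{.}
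\emph{Run \rct and then $\probe(\gamma)$. A node whose degree $d$ is much larger
than its slack either gets slack $\poly(\gamma)\cdot d$, or is left with degree
$O(\gamma d)$.}
\medskip

Two observations let us treat all degrees at once. First, a neighbor with a small
palette is itself a source of slack. So if little slack is generated, the
covering sets are large enough for concentration bounds. Second, \trycolor favors
small palettes, so a single pick blocks only $O(\log n)$ other nodes. This makes
the slack concentrated, even though palette sizes are unrelated.

Suppose that degree divided by slack is at most $R$ at all nodes. The lemma, with
$\gamma$ a small negative power of $R$, improves this bound to $R^{1-\Omega(1)}$.
After $O(\log\log n)$ iterations the ratio is polylogarithmic everywhere. From
there, ordinary trials and one multi-color trial color all nodes with large
palettes.

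\paragraph{Coloring Small Degree Graphs.}
We shatter the remaining graph~\cite{BEPS16} and color the components by local
rounding~\cite{GK21}. Fixing colors one bit at a time, as in~\cite{BKM20,GK21},
is too slow for colors with $\Theta(\log n)$ bits. The usual remedy is a hash
function chosen within each cluster of a network decomposition~\cite{HKMT21}. We
avoid this. Each node repeatedly halves its own list at the median, and our
potential function depends only on the intervals spanned by the neighbors' lists.

\section{Top Level Algorithm and Paper Outline}

\begin{algorithm}[H]
\caption{Main Algorithm ($c_0$ is a large constant)}\label{alg:main}
\begin{algorithmic}[1]
\STATE $R\gets n$
\WHILE{$R\ge(c_0\log n)^{125}$}
\STATE $\gamma\gets R^{-1/125}$
\STATE Step 1: $\rct(\gamma^{19}/200)$, then $\probe(\gamma)$
(Sections~\ref{sec:probe} and~\ref{sec:ratio})
\STATE $R\gets R^{249/250}$
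\ENDWHILE
\STATE Step 2: Color the nodes with large palettes (Section~\ref{sec:large})
\STATE Step 3: Color the remaining small degree graph (Section~\ref{sec:small})
\end{algorithmic}
\end{algorithm}

\noindent\textbf{Theorem~\ref{thm:main}.}
\emph{Let $G$ be a graph with at most $n$ nodes, in which every node $v$ has a
list of at least $\deg(v)+1$ colors from $[U]$, where $U=\poly(n)$.
Algorithm~\ref{alg:main} properly colors $G$ from these lists in
$O(\log^3\log n)$ rounds of \BCONGEST, with high probability. More generally, the
problem can be solved in $O(\log\log n+T)$ rounds, where $T$ is the time needed
for $n$-node instances of maximum degree $O(\log^2 n)$.}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:reduction}]
The loop makes $O(\log\log n)$ iterations of $O(1)$ rounds each. By
Lemma~\ref{lem:ratio}, it leaves every node with degree at most $\poly(\log n)$
times its slack. By Lemma~\ref{lem:large}, Step~2 then takes $O(\log\log n)$
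rounds and leaves only nodes with fewer than $\theta=O(\log^2 n)$ available
colors. A palette is always larger than the current degree, and at least as large
as the initial slack. This proves Theorem~\ref{thm:reduction}. By
Theorem~\ref{thm:small}, Step~3 takes $O(\log^3\log n)$ rounds.
\end{proof}

\section{Definitions and Notation}

Nodes know $n$ and $U$, have distinct $O(\log n)$-bit identifiers, and use
private randomness. Local computation is unrestricted, as is standard in these
models. An event holds \emph{with high probability} (w.h.p.) if it fails with
probability at most $n^{-a}$, for a constant $a$ of our choice. Other constants
may depend on $a$. We take union bounds over polynomially many such events
without comment. Logarithms are base two.

Colored nodes are removed from the graph. Thus $N(v)$ is the set of uncolored
neighbors of $v$, and $N[v]=N(v)\cup\{v\}$. We write
\[
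d_v=|N(v)|,\qquad p_v=|\Psi(v)|,\qquad s_v=p_v-d_v .
\]
Coloring a neighbor removes at most one color from $\Psi(v)$, so the slack $s_v$
never decreases. In particular, $p_v\ge|N[v]|$ at all times. Let $\mu_v$ be the
uniform distribution on $\Psi(v)$. For any two nodes $u$ and $w$,
\begin{equation}\label{eq:collision}
\sum_c\mu_u(c)\mu_w(c)=\frac{|\Psi(u)\cap\Psi(w)|}{p_up_w}\le\frac1{p_u}.
\end{equation}

The next notion is used only in the analysis. The symbol $\sd$ denotes symmetric
difference.

\begin{definition}[cluster]
A set $K$ of uncolored nodes and a set $P$ of colors form an \emph{$h$-cluster}
if $|\Psi(v)\sd P|+|N[v]\sd K|\le h$ for every $v\in K$.
\end{definition}

\begin{observation}\label{obs:persist}
Let $(K,P)$ be an $h$-cluster, and color any set of nodes. Let $K'$ be the
uncolored part of $K$, and let $P'$ be $P$ without the colors taken in $K$. Then
$(K',P')$ is an $h$-cluster.
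\end{observation}
\begin{proof}
Let $v\in K'$. A color enters $\Psi(v)\sd P$ only if it is removed from exactly
one of the two sets. It was then taken by a node of $N[v]\sd K$, and that node
leaves this difference. Different colors are charged to different nodes.
\end{proof}

\section{Fast Degree Reduction with ProbingTrial}\label{sec:probe}

\begin{lemma}[probing]\label{lem:probe}
Let $\gamma\le1/2$ and $h\ge1$, and let $(K,P)$ be an $h$-cluster. After
$\probe(\gamma)$, w.h.p.\ the number of uncolored nodes in $K$ is
$O(\gamma|K|+\gamma^{-6}h+\gamma^{-7}\log n)$.
\end{lemma}
\begin{proof}
Let $m=|K|$. We may assume $k^2h\le m$, since otherwise the bound is trivial.
Then every $v\in K$ satisfies
\[
p_v\ge|N[v]|\ge m-h\ge(1-\gamma/2)m\ge m/2 .
\]
Fix the picks of all nodes outside $K$ arbitrarily. Write
$P=\{c_1<\dots<c_{|P|}\}$. If a node $u\in K$ picks $c_i$, we call $i_u=i$ its
\emph{position}.

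\smallskip\noindent\emph{Good nodes.}
If a node $w$ gets a candidate, then at most $k-1$ colors were assigned before
it. So its candidate is among the $k$ smallest colors of $\Psi(w)$ that are at
least $x_w$. For $v\in K$, let $D_v$ consist of $\Psi(v)\sd P$, together with
these at most $k$ colors for each $w\in N(v)\setminus K$ that made a pick. Then
$D_v$ is fixed, $|D_v|\le kh$, and $D_v$ contains the picks and the candidates of
all neighbors of $v$ outside $K$.

Call an index $i$ \emph{safe for $v$} if $k\le i\le|P|-k+1$ and the interval
$[c_{i-k+1},c_{i+k-1}]$ contains no color of $D_v$. A color lies in fewer than
$2k$ such intervals, so at most $2k+2k^2h\le4k^2h$ indices are unsafe. A node
$v\in K$ is \emph{good} if
\begin{enumerate}
\item[(G1)] it has a position $i_v$ that is safe for $v$, and
\item[(G2)] at most $k$ nodes of $K$ have a position in the \emph{window}
$(i_v-k,i_v]$, and all of them belong to $N[v]$.
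\end{enumerate}

\smallskip\noindent\emph{Good nodes have distinct candidates.}
Let $v$ be good. Its palette agrees with $P$ on $[c_{i_v-k+1},c_{i_v+k-1}]$, and
no neighbor outside $K$ picks a color there. So $Q_v$ consists exactly of the
nodes of $K$ that have a position in the window of $v$ and do not come after $v$.
These nodes are inserted in order of position. Each receives either its own
position or the slot after its predecessor's, whichever is larger. Unrolling this
recurrence shows that $v$ has the candidate $y_v=c_{\sigma(v)}$, where
\[
\sigma(v)=\max_{w\in Q_v}\big(i_w+b(w,v)\big)\in[i_v,\,i_v+k-1].
\]
Here $b(w,v)$ is the number of nodes of $K$ that have a position, come strictly
after $w$, and do not come after $v$. In particular $y_v\notin D_v$, so no
neighbor outside $K$ has the candidate $y_v$.

Let $u$ and $v$ be good, with $u$ before $v$, and let $w\in Q_u$ attain the
maximum for $u$. If $i_w>i_v-k$, then $w\in Q_v$, and
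$\sigma(v)\ge i_w+b(w,v)>i_w+b(w,u)=\sigma(u)$. If $i_w\le i_v-k$, then
$\sigma(u)\le i_w+k-1<i_v\le\sigma(v)$. In both cases $y_u\ne y_v$.

A good node can therefore be blocked only by a node of $K$ that is not good, and
each such node blocks at most one good node. If $Z$ nodes of $K$ are not good,
then at most $2Z$ nodes of $K$ stay uncolored.

\smallskip\noindent\emph{Most nodes are good.}
Condition (G1) fails with probability at most $\gamma+(h+4k^2h)/p_v$, which is at
most $\gamma+10k^2h/m$. Fix a pick of $v$ that satisfies (G1), and let $X$ count
the other nodes of $K$ with a position in its window. This is a sum of
independent indicators, and
\[
\E[X]\le m\cdot\frac{(1-\gamma)k}{(1-\gamma/2)m}\le(1-\gamma/2)k .
\]
By Chebyshev's inequality, $\Pr[X\ge k]\le k/(\gamma k/2)^2\le4\gamma$. The
probability that a node of $K\setminus N[v]$ has a position in the window is at
most $2kh/m$. Hence $\E[Z]\le5\gamma m+12k^2h$.

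In any outcome, at most $k$ good nodes have a given index $j$ in their windows.
Indeed, the window of the last of them contains the positions of all of them, and
(G2) applies. Changing the choice of one node $u\in K$ can affect only $u$ and
the nodes whose windows contain the old or the new position of $u$. So it changes
$Z$ by at most $2k+1$. By Lemma~\ref{lem:mcd}, w.h.p.\
$Z\le\E[Z]+O(k\sqrt{m\log n})$. Finally,
$k\sqrt{m\log n}\le\gamma m+k^2\gamma^{-1}\log n$ and $k\le2\gamma^{-3}$.
\end{proof}

\section{Step 1: Slack Generation or Degree Reduction}\label{sec:ratio}

Fix an uncolored node $z$, and let $A=N(z)$, $d=d_z$ and $s=s_z$. All quantities
refer to the state at the start of an iteration. The \emph{load} of a color $c$
is $\lambda(c)=\sum_{u\in A}\mu_u(c)$. The loads sum to $d$.

For every color $c$ of positive load, we divide the nodes of $A$ that have $c$ in
their palettes into groups. If $\lambda(c)\le7$, they form one group. Otherwise
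we form groups $g$ with $3\le\sum_{u\in g}\mu_u(c)\le7$. This can be done
greedily, because each term is at most $1/2$. A \emph{cell} is a pair $X=(c,g)$
of a color and one of its groups. It is \emph{inner} if $c\in\Psi(z)$, and
\emph{outer} otherwise. Define
\[
\lambda(X)=\sum_{u\in g}\mu_u(c),\qquad
\kappa(X)=\sum_{u\in g}\ \sum_{w\in g\setminus N[u]}\mu_u(c)\mu_w(c),
\]
and
\[
\alpha=\sum_{X\text{ outer}}\lambda(X),\qquad
\beta=\sum_{X\text{ inner}}\kappa(X).
\]
Thus $\alpha$ measures picks outside the palette of $z$, and $\beta$ measures
equal picks by non-adjacent neighbors. We show that $z$ gains slack if
$\alpha+\beta$ is large, and that $A$ is covered by clusters if it is small.

\subsection{Slack Generation}

Counting successes as the difference of two concentrated quantities is a standard
device~\cite{MR02}, also used in~\cite{HKMT21}.

\begin{lemma}\label{lem:slack}
Let $\pi\le1/14$. Suppose that $\alpha+\beta\ge200\pi d$ and
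$d\ge c_1\pi^{-6}\log^3n$, for a large enough constant $c_1$. Then $\rct(\pi)$
increases the slack of $z$ by at least $\pi^3d$, w.h.p.
\end{lemma}
\begin{proof}
An outer cell $(c,g)$ is \emph{hit} if some node of $g$ picks $c$. An inner cell
is \emph{hit} if two non-adjacent nodes of $g$ pick $c$. A node $w$ \emph{spoils}
a hit cell if it picks $c$ and has a neighbor $u\in g$ with $w\prec u$ that also
picks $c$.

Suppose that $j\ge1$ cells of color $c$ are hit and not spoiled. If they are
outer, at least $j$ neighbors of $z$ take $c$, and $\Psi(z)$ loses nothing
through them. If they are inner, at least $2j$ neighbors take $c$, and $\Psi(z)$
loses one color through them. Either way, color $c$ adds at least $j$ to the
slack. No color lowers the slack.

If $\alpha\ge100\pi d$, we consider only the outer cells. Otherwise
$\beta\ge100\pi d$, and we consider only the inner cells. Let $H$ be the number
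of considered cells that are hit, and $S$ the number that are spoiled. The slack
grows by at least $H-S$.

\smallskip\noindent\emph{Expectations.}
By \eqref{eq:collision} and $d_u\le p_u$,
\begin{equation}\label{eq:conflicts}
\sum_{u\in A}\sum_{w\in N(u)}\sum_c\mu_u(c)\mu_w(c)\le d .
\end{equation}
With probability at least $\pi\lambda(X)(1-7\pi)\ge\pi\lambda(X)/2$, exactly one
node of an outer cell $X$ picks its color. So for outer cells
$\E[H]\ge50\pi^2d$, while $\E[S]\le\pi^2d$ by \eqref{eq:conflicts}.

With probability at least $\pi^2\kappa(X)/4$, exactly two nodes of an inner cell
$X$ pick its color, and they are non-adjacent. So for inner cells
$\E[H]\ge25\pi^3d$. If an inner cell $(c,g)$ is spoiled through the edge
$\{u,w\}$, then a third node of $g$ also picks $c$, because a non-adjacent pair
does. For given $u$, $w$ and $c$, this has probability at most $7\pi$,
independently of the picks of $u$ and $w$. Hence $\E[S]\le7\pi^3d$. In both
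cases, $\E[H]-2\E[S]\ge11\pi^3d$.

\smallskip\noindent\emph{Concentration.}
The count $H$ depends on the $d$ choices made in $A$, and each of them affects it
by at most one. By Lemma~\ref{lem:mcd}, w.h.p.\ $H\ge\E[H]-O(\sqrt{d\log n})$.

Fix a node $w$ and its pick. The expected number of neighbors $u\succ w$ with the
same pick is at most $\sum_{u\in N(w),\,u\succ w}1/p_u\le d_w/p_w<1$. So w.h.p.\
no node spoils more than $M=O(\log n)$ cells. Let $S'$ be the largest number of
considered cells that can each be assigned a node spoiling it, with no node
assigned more than $M$ times. Then $S'\le S\le d$ always, and $S'=S$ w.h.p.

If one node $v$ changes its choice, such an assignment stays valid after we
delete the cells assigned to $v$ and the cell that contains the old pick of $v$.
So $S'$ changes by at most $M+1$. Four picks per cell certify an assignment. By
Markov's inequality, $S'\le2\E[S]$ with probability at least $1/2$. Apply
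Lemma~\ref{lem:tal} with $t=\Theta(\sqrt{\log n})$ and
$b=\lceil2\E[S]+2t(M+1)\sqrt d\,\rceil$. Either $b>d$, or
$\Pr[S'\ge b]\le2e^{-t^2/4}$. Thus w.h.p.\
\[
H-S\ge11\pi^3d-O(\sqrt d\,\log^{3/2}n)\ge\pi^3d .\qedhere
\]
\end{proof}

\subsection{Neighborhoods That Yield Little Slack}

The next lemma involves no randomness. Part (ii) says that a set which is small
in each of the clusters is also small in $A$.

\begin{lemma}[cluster cover]\label{lem:cover}
Let $0<\delta\le1/2$, and suppose that $s\le\eta d$ and $\alpha+\beta\le\eta d$.
Then there are a set $B\subseteq A$ and sets $K_u\subseteq A$, for $u\in B$, with
the following properties.
\begin{enumerate}
\item[(i)] For every $u\in B$, we have $|K_u|\le p_u$ and $p_u\ge1/\delta$, and
$(K_u,\Psi(u))$ is a $4\delta p_u$-cluster.
\item[(ii)] Every $Y\subseteq A$ satisfies
$\displaystyle|Y|\le\sum_{u\in B}\frac{|Y\cap K_u|}{p_u}
+\Big(\delta+\frac{450\eta}{\delta^2}\Big)d$.
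\end{enumerate}
\end{lemma}
\begin{proof}
Call a color of $\Psi(z)$ \emph{light} if its load is at most $7$, and
\emph{heavy} otherwise. Let $\Lambda$ be the total load of the heavy colors.
Write $\beta=\beta_{\rm light}+\beta_{\rm heavy}$ accordingly. A \emph{link} is
an ordered pair $(u,w)\in A\times A$ with $w\in N[u]$, so $u=w$ is allowed. Its
\emph{weight} is
\[
\nu(u,w)=\sum_{c\text{ light}}\mu_u(c)\mu_w(c).
\]
Weights are symmetric, and $\nu(u,w)\le1/p_u$ by \eqref{eq:collision}. Hence the
\emph{deficit} $\tau(u)=1-\sum_w\nu(u,w)$ is nonnegative, where the sum is over
links. Let $\tau=\sum_{u\in A}\tau(u)$.

\smallskip\noindent\emph{The total deficit is small.}
Let $e(c)$ be the sum of $\mu_u(c)\mu_w(c)$ over all links. Then
$\sum_ce(c)\le d$, and the light colors contribute exactly $d-\tau$ to this sum.
There are at most $d+s$ light colors, and each has at most one cell. Using
$\lambda^2\ge2\lambda-1$,
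\[
d-\tau+\beta_{\rm light}=\sum_{c\text{ light}}\lambda(c)^2
\ge2(d-\alpha-\Lambda)-(d+s).
\]
So $\tau\le s+2\alpha+2\Lambda+\beta_{\rm light}$. Every cell of a heavy color
has load at least $3$, which gives
\[
3\Lambda\le\sum_{X\text{ of a heavy color}}\lambda(X)^2
\le\sum_{c\text{ heavy}}e(c)+\beta_{\rm heavy}\le\tau+\beta_{\rm heavy}.
\]
Together, these inequalities give $\Lambda\le s+2\alpha+\beta$, and then
$\tau\le3(s+2\alpha+\beta)\le9\eta d$.

We can also write
\[
\tau(u)=\sum_w\Big(\frac1{p_u}-\nu(u,w)\Big)+\frac{p_u-|N[u]\cap A|}{p_u}.
\]
All terms are nonnegative and $p_u\ge|N[u]|$, so
\begin{equation}\label{eq:deficit}
\sum_{\text{links }(u,w)}\Big(\frac1{p_u}-\nu(u,w)\Big)\le\tau
\qquad\text{and}\qquad
\frac{|N[u]\setminus A|}{p_u}\le\tau(u).
\end{equation}

\smallskip\noindent\emph{Most weight is on links between similar nodes.}
Define
\[
f_1(u,w)=\frac{|\Psi(u)\setminus\Psi(w)|}{p_u},\qquad
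f_2(u,w)=\frac{|N[u]\setminus N[w]|}{p_u},\qquad f=f_1+f_2 .
\]
By \eqref{eq:collision}, we have $\nu(u,w)\le(1-f_1(u,w))/p_w$. Therefore
\[
\nu(u,w)f_1(u,w)\le\frac{f_1(u,w)}{p_w}\le\frac1{p_w}-\nu(w,u),
\]
and \eqref{eq:deficit} gives $\sum\nu f_1\le\tau$, where the sum is over links.

In $\sum\nu f_2$, the nodes of $N[u]\setminus A$ contribute at most $\tau$, again
by \eqref{eq:deficit}. Since $\mu_u(c)=1/p_u$ on $\Psi(u)$, the nodes in $A$
contribute
\[
J=\sum_{u\in A}\ \sum_{\substack{w,w'\in N[u]\cap A\\ w'\notin N[w]}}\
\sum_{c\text{ light}}\mu_u(c)\,\mu_w(c)\,\mu_u(c).
\]
Bound the last factor by $\mu_{w'}(c)+(\mu_u(c)-\mu_{w'}(c))^+$. For the first
part, summing over $u$ yields a factor of at most $\lambda(c)\le7$, so this part
is at most $7\beta$. For the second part, summing over $w$ yields such a factor.
Thus
\[
J\le7\beta+7\sum_{\text{links }(u,w')}\frac{\mathrm{TV}(u,w')}{p_u},
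\qquad\text{where}\quad
\mathrm{TV}(u,w')=\sum_c(\mu_u(c)-\mu_{w'}(c))^+ .
\]
We have $\mathrm{TV}(u,w')=\max\{f_1(u,w'),f_1(w',u)\}\le1$, and hence
\[
\frac{\mathrm{TV}(u,w')}{p_u}\le\Big(\frac1{p_u}-\nu(u,w')\Big)
+\nu(u,w')\big(f_1(u,w')+f_1(w',u)\big).
\]
The right-hand side sums to at most $3\tau$. So $J\le7\beta+21\tau$, and
altogether
\begin{equation}\label{eq:similar}
\sum_{\text{links }(u,w)}\nu(u,w)f(u,w)\le23\tau+7\beta\le214\eta d .
\end{equation}

\smallskip\noindent\emph{The clusters.}
Let $K_u$ be the set of $w\in N[u]\cap A$ with $f(u,w)\le\delta$ and
$f(w,u)\le\delta$. Let $B$ be the set of $u\in A$ with
$\sum_{w\in K_u}\nu(u,w)\ge1-\delta$. By \eqref{eq:similar} and the symmetry of
$\nu$, the links $(u,w)$ with $w\notin K_u$ weigh at most $428\eta d/\delta$ in
total. Consequently,
\[
|A\setminus B|\le\frac{\tau+428\eta d/\delta}{\delta}\le\frac{437\eta d}{\delta^2}.
\]

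Let $u\in B$. Since $\nu(u,w)\le1/p_u$, we have $|K_u|\ge(1-\delta)p_u$. On the
other hand, $K_u\subseteq N[u]\setminus\{z\}$, so $|K_u|\le p_u-1$. It follows
that $p_u\ge1/\delta$ and $|N[u]\setminus K_u|\le\delta p_u$. For $w\in K_u$, the
bound $f_1(w,u)\le1/2$ gives $p_w\le2p_u$. Therefore
\[
|\Psi(w)\sd\Psi(u)|+|N[w]\sd K_u|\le\delta(p_u+p_w)+\delta p_u\le4\delta p_u .
\]
This proves (i).

For (ii), write $|Y|=\sum_{w\in Y}\big(\tau(w)+\sum_u\nu(u,w)\big)$. The deficits
contribute at most $9\eta d$. The links with $u\notin B$ contribute at most
$|A\setminus B|$. Those with $u\in B$ and $w\notin K_u$ contribute at most
$\delta d$. The remaining links contribute at most
$\sum_{u\in B}|Y\cap K_u|/p_u$.
\end{proof}

\subsection{Reducing the Ratio of Degree to Slack}

\begin{lemma}[dichotomy]\label{lem:dichotomy}
There is a constant $C$ such that the following holds for all large enough $c_0$.
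Let $\gamma\le1/(c_0\log n)$, and suppose that $d\ge\gamma^{-120}s$. Run
$\rct(\gamma^{19}/200)$ and then $\probe(\gamma)$. W.h.p., $z$ is colored, or has
slack at least $\gamma^{60}d$, or has at most $C\gamma d$ uncolored neighbors.
\end{lemma}
\begin{proof}
Set $\delta=\gamma^9$, $\eta=\gamma^{19}$ and $\pi=\eta/200$. Since $s\ge1$, we
have $d\ge\gamma^{-120}\ge c_1\pi^{-6}\log^3n$. If $\alpha+\beta\ge\eta d$, then
by Lemma~\ref{lem:slack} the first trial gives $z$ slack at least
$\pi^3d\ge\gamma^{60}d$, w.h.p. The second trial cannot lower it.

Otherwise Lemma~\ref{lem:cover} applies, because $s\le\eta d$. Let $Y$ be the set
of nodes in $A$ that are uncolored after both trials, and let $u\in B$. By
Observation~\ref{obs:persist}, the uncolored part of $K_u$ still forms a
$4\delta p_u$-cluster after the first trial, whatever its outcome. By
Lemma~\ref{lem:probe}, w.h.p.\
\[
|Y\cap K_u|=O(\gamma p_u+\gamma^{-6}\delta p_u+\gamma^{-7}\log n)=O(\gamma p_u),
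\]
where we used $p_u\ge\gamma^{-9}$ and $\log n\le1/\gamma$. Since
$\eta/\delta^2=\gamma$, Lemma~\ref{lem:cover}(ii) gives $|Y|=O(\gamma d)$.
\end{proof}

\begin{lemma}\label{lem:ratio}
When the loop of Algorithm~\ref{alg:main} ends, w.h.p.\ every uncolored node $v$
satisfies $d_v\le(c_0\log n)^{125}s_v$.
\end{lemma}
\begin{proof}
We show that $d_v\le Rs_v$ is an invariant of the loop. It holds for $R=n$.
Degrees never rise and slack never falls, so a node with $d_v<\gamma^{-120}s_v$
keeps this property. For any other node, Lemma~\ref{lem:dichotomy} bounds the new
ratio by $\max\{\gamma^{-60},C\gamma R\}$. Now $\gamma^{-120}=R^{240/250}$ and
$C\gamma R=CR^{248/250}$. Both are at most $R^{249/250}$, because
$R^{1/250}\ge\sqrt{c_0}\ge C$.
\end{proof}

\section{Step 2: Coloring Nodes with Large Palettes}\label{sec:large}

Call an uncolored node \emph{$\theta$-large} if its palette currently has at
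least $\theta$ colors. The set of such nodes can only shrink. The following is a
variant of a lemma from~\cite{BEPS16}.

\begin{lemma}\label{lem:constant}
There is a constant $c_2$ such that the following holds for
$\theta\ge c_2\log n$. Run $r=O(\log\log n)$ iterations of $\rct(1/4)$, each among
the nodes that are $\theta$-large at its start. W.h.p., a node of initial degree
$d$ then has at most $\max\{0.95^rd,\ c_2\log n\}$ neighbors that are
$\theta$-large.
\end{lemma}
\begin{proof}
Consider one iteration and a set $S$ of at least $c_2\log n$ participants. First
reveal which nodes wake up. W.h.p., at least $|S|/5$ nodes of $S$ wake up, and
every participant $v$ has at most $p_v/2$ awake neighbors. Then reveal the picks
in the order $\prec$. Given all earlier picks, each awake node succeeds with
probability at least $1/2$. By Lemma~\ref{lem:chernoff}, w.h.p.\ at least
$|S|/20$ nodes of $S$ are colored. Apply this in each iteration to the
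$\theta$-large neighbors of each node.
\end{proof}

To finish, the nodes try many colors at once~\cite{SW10}. They describe their
sets of colors by indices into a fixed family, as with the representative sets of
Halld\'orsson and Nolin~\cite{HN21}. A neighbor does not know which colors of the
announced set are in the sender's palette, so it avoids the entire set.

\begin{lemma}\label{lem:family}
For some $\ell=O(\log n)$ and every $p\in[\ell,U]$, there is a family of
$\poly(n)$ subsets of $[U]$ such that a uniformly random member $S$ has the
following properties, for each fixed $X\subseteq[U]$. If $|X|\le p$, then w.h.p.\
$|S\cap X|\le2\ell$. If $|X|\ge p/2$, then w.h.p.\ $S\cap X\ne\emptyset$.
\end{lemma}
\begin{proof}
Sample a set by including each color independently with probability $\ell/p$. It
violates the requirements for a fixed $X$ with probability at most
$e^{-\ell/3}+e^{-\ell/2}\le n^{-a}$. Take $F=\lceil3n^a(U+1)\rceil$ independent
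samples. The probability that more than $2n^{-a}F$ of them violate the
requirements for $X$ is at most $e^{-(U+1)}$. A union bound over the $2^U$ sets
$X$ shows that a suitable family exists.
\end{proof}

All nodes use the lexicographically first such family. Finding it is the only
step of our algorithm that needs more than polynomial local computation.

\begin{lemma}\label{lem:large}
Suppose that $d_v\le Rs_v$ for all nodes, where $R=\poly(\log n)$, and let
$\theta=4\ell c_2\log n$. In $O(\log\log n)$ rounds, we can extend the coloring so
that w.h.p.\ no $\theta$-large node remains.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:constant} with $r$ such that $0.95^rR\le1/(4\ell)$. The
palette of a node is at least as large as its earlier slack. So afterwards every
$\theta$-large node $v$ has at most $p_v/(4\ell)$ neighbors that are
$\theta$-large.

Each $\theta$-large node $v$ now draws a set $S_v$ from the family for $p=p_v$,
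and broadcasts $p_v$ and the index of $S_v$. Let
\[
X_v=\Psi(v)\setminus\bigcup\{S_w: w\in N(v)\text{ is $\theta$-large and }w\succ v\}.
\]
The node takes a color from $S_v\cap X_v$, if there is one. The coloring stays
proper: if $v\prec w$ are adjacent, the color of $w$ is in $S_w$ and that of $v$
is not.

For $w\succ v$ we have $p_v\le p_w$, so w.h.p.\ $|S_w\cap\Psi(v)|\le2\ell$. Hence
w.h.p.\ $|X_v|\ge p_v/2$. The set $X_v$ is independent of $S_v$, so w.h.p.\ they
intersect.
\end{proof}

\section{Step 3: Coloring Small Degree Graphs}\label{sec:small}

\begin{theorem}\label{thm:small}
On graphs of maximum degree $\poly(\log n)$, with colors from $[\poly(n)]$, the
$(\deg+1)$-list coloring problem can be solved in $O(\log^3\log n)$ rounds of
\BCONGEST, w.h.p.
\end{theorem}

\paragraph{Shattering.}
This part follows~\cite{BEPS16}. Apply Lemma~\ref{lem:constant} with
$\theta=c_2\log n$. After $O(\log\log n)$ rounds, the $\theta$-large nodes induce
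a graph of maximum degree $O(\log n)$, and all other nodes have degree less than
$\theta$. We color the first set and then the second. It therefore suffices to
solve an instance on a graph $H$ with degree bound $D=O(\log n)$, where $D\ge2$.

Run $r$ iterations of $\rct(1/4)$ on $H$. By \eqref{eq:collision}, in each
iteration an uncolored node succeeds with probability at least $3/16$. Given the
state at the start of the iteration, these events are independent for nodes at
pairwise distance at least $3$ in $H$. So any $m$ such nodes all stay uncolored
with probability at most $(13/16)^{rm}$.

A connected set of at least $m(D^2+1)$ nodes contains $m$ nodes that are at
pairwise distance at least $3$ and are connected in $H^3$. To find them,
repeatedly add a node at distance exactly $3$ from those already chosen. There
are at most $n(4D^3)^m$ connected $m$-sets in $H^3$. Take $m=\lceil\log n\rceil$
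and a large enough $r=O(\log D)$. Then w.h.p.\ every uncolored component has
$O(\log^3n)$ nodes.

The rest is deterministic. We first compute an auxiliary proper coloring with
$O(D^2)$ colors. Linial's algorithm~\cite{Lin92} does this in $O(\log^*n)$ rounds,
and it uses only broadcasts.

\paragraph{Local Rounding.}
The next lemma is a broadcast version of the rounding step
of~\cite{GK21,FGGKR23}. It uses the defective colorings of~\cite{Kuh09,BEG18}. We
include a proof to show that broadcasts suffice.

\begin{lemma}\label{lem:round}
Let $t=\Theta(\log\log n)$ be an integer. Suppose that both endpoints of each
edge $e$ know a cost function $f_e:\{0,1\}^2\to\mathbb R_{\ge0}$, and let $w_e$ be
its average value. In $O(t)$ rounds, the nodes can choose one bit each so that,
in every component, the total cost is at most $(1+9/t)\sum_ew_e$.
\end{lemma}
\begin{proof}
Let $w(v)$ be the total weight $w_e$ of the edges at $v$, and let $w$ be the total
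weight of the component. We first split the nodes into $O(t)$ classes, so that
the edges inside classes weigh at most $3w/t$.

The auxiliary colors have $\rho=O(t)$ bits. Encode them as distinct polynomials
$g_v$ of degree at most $\rho$ over a prime field of size $Q\ge\rho t$, where
$Q=O(t^2)$. By averaging, each node $v$ has a point $x$ at which the edges to
neighbors $u$ with $g_u(x)=g_v(x)$ weigh at most $w(v)/t$. It broadcasts the
\emph{label} $(x,g_v(x))$. The edges between equal labels weigh at most $w/t$ in
total.

Next take a prime $q=O(t)$ with $q>9t$ and $q^5\ge Q^2$. Encode the labels as
distinct monic polynomials $h_v$ of degree $5$ over $\mathbb F_q$. In round
$x=0,\dots,q-1$, a neighbor $u$ with a different label \emph{threatens} $v$ if
$h_u(x)=h_v(x)$, or if $u$ has already joined the class $h_v(x)$. An undecided
node $v$ joins the class $h_v(x)$, and announces this, if the edges to
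threatening neighbors weigh at most $w(v)/t$. A neighbor threatens $v$ in at most
$4+5$ rounds, so $v$ joins some class. An edge inside a class with different
labels is a threat to the endpoint that joins last, at the time when it joins.
Such edges therefore weigh at most $2w/t$.

Now process the classes one at a time. Each node of the current class chooses the
bit that minimizes the expected cost of its edges to other classes, treating the
undecided bits as uniformly random. Nodes that choose simultaneously share no
such edge. Hence the expected total cost of the edges between classes never
increases. An edge inside a class costs at most $4w_e$, so these edges add at
most $3\cdot3w/t$.
\end{proof}

\paragraph{Halving the Lists.}

\begin{lemma}\label{lem:wave}
Let $W$ be a component of the uncolored subgraph of $H$. In $O(\log^2\log n)$
rounds, we can color at least $|W|/18$ of its nodes, in all components
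simultaneously.
\end{lemma}
\begin{proof}
Each node $v$ selects $L_v\subseteq\Psi(v)$ whose size is the largest power of
two that is at most $d_v+1$. Let $I_v=[\min L_v,\max L_v]$, and define
\[
\Phi=\sum_{u\in W}\sum_{v\in N(u)}\frac{|L_v\cap I_u|}{|L_u|\,|L_v|}.
\]
Initially, $\Phi\le\sum_ud_u/|L_u|\le2|W|$.

We perform $J=\lceil\log(D+1)\rceil$ halving steps. In each, let $L_v^0$ and
$L_v^1$ be the lower and upper halves of $L_v$, with intervals $I_v^0$ and
$I_v^1$. If $|L_v|=1$, both halves equal $L_v$. Each node will keep one half. The
cost $f_e$ of an edge is its contribution to the new value of $\Phi$, as a
function of the two choices. For any set $L$ and any interval $I$,
\[
\frac12\sum_{i=0}^1\frac{|L\cap I_u^i|}{|L_u^i|}\le\frac{|L\cap I_u|}{|L_u|}
\qquad\text{and}\qquad
\frac12\sum_{j=0}^1\frac{|L_v^j\cap I|}{|L_v^j|}=\frac{|L_v\cap I|}{|L_v|}.
\]
Hence $\sum_ew_e\le\Phi$. We choose the halves by Lemma~\ref{lem:round} with
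$t=18J$.

For this, both endpoints must learn $f_e$. Each node $v$ broadcasts $|L_v|$ and
the endpoints of $I_v^0$ and $I_v^1$. It must then tell each neighbor $u$ the
four numbers $|L_v^j\cap I_u^i|$. The product of the pairwise differences of its
neighbors' identifiers has $O(\log^3n)$ prime divisors. So there is a prime of
size $\poly(\log n)$ modulo which these identifiers are distinct. The node
broadcasts this prime and, for each neighbor, the residue of its identifier
followed by the four numbers. This is $O(D\log\log n)$ bits, and takes
$O(\log\log n)$ rounds.

After the $J$ steps, each $L_v$ consists of one color, and
$\Phi\le2|W|(1+\frac1{2J})^J\le4|W|$. Now $\Phi$ is the sum, over all nodes, of
the number of neighbors with the same color. So at least half of the nodes have
at most $8$ such neighbors. On these nodes, compute a maximal independent set of
the graph of monochromatic edges. Since the degree is at most $8$, Linial's
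algorithm followed by a greedy sweep does this in $O(\log^*n)$ rounds. The set
has at least $|W|/18$ nodes, and they keep their colors.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Shattering takes $O(\log\log n)$ rounds and leaves components with $O(\log^3n)$
nodes. They are completely colored by $O(\log\log n)$ applications of
Lemma~\ref{lem:wave}. This is done for each of the two instances of degree
$O(\log n)$, for a total of $O(\log^3\log n)$ rounds.
\end{proof}

\appendix
\section{Concentration Bounds}

\begin{lemma}[Chernoff bounds]\label{lem:chernoff}
Let $X$ be a sum of $m$ indicator variables. If they are independent and
$\E[X]\le b$, then $\Pr[X\ge2b]\le e^{-b/3}$. If each equals $1$ with probability
at least $q$, given any values of the earlier ones, then
$\Pr[X\le(1-\varepsilon)qm]\le e^{-\varepsilon^2qm/2}$ for $0<\varepsilon<1$.
\end{lemma}

\begin{lemma}[bounded differences~\cite{McD89}]\label{lem:mcd}
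Let $X$ be a function of $m$ independent trials, such that changing one trial
changes $X$ by at most $c$. Then
$\Pr[|X-\E[X]|\ge t]\le2e^{-2t^2/(c^2m)}$ for every $t>0$.
\end{lemma}

\begin{lemma}[Talagrand's inequality, see {\cite[Section 7.7]{AS16}}]\label{lem:tal}
Let $X$ be a nonnegative integer-valued function of independent trials, such that
changing one trial changes $X$ by at most $c$. Suppose that whenever $X\ge b$ for
a positive integer $b$, there are at most $rb$ trials whose outcomes alone imply
$X\ge b$. Then, for every positive integer $b$ and every $t>0$,
\[
\Pr\big[X\le b-tc\sqrt{rb}\,\big]\cdot\Pr[X\ge b]\le e^{-t^2/4}.
\]
\end{lemma}

\end{document}
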